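\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\tW}{\widetilde W}
\newcommand{\cD}{\mathcal D}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Mod}{\mathrm{Mod}\text{-}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] #1 \end{enumerate}}

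\begin{document}
\title[Hecke algebras and the range of coefficients]{Hecke algebras for reductive $p$-adic groups:\\ the exact range of coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a connected reductive group over a non-archimedean local field with residue field $\F_q$ of characteristic $p$, and let $R$ be a commutative ring in which $p$ is invertible. We determine exactly when the category of all smooth $RG$-modules is a product of module categories of affine Hecke algebras, with coefficients in endomorphism rings of cuspidal modules. The condition is explicit. For split $G$ it says that $|(G/B)(\F_q)|$ is a unit in $R$.

In that range we give Iwahori--Matsumoto presentations of the algebras, and outside it we show that no such description exists. On the way we classify, for every $G$, the primes $\ell\neq p$ modulo which all irreducible cuspidal representations of Levi subgroups are supercuspidal.
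\end{abstract}

\tableofcontents

\section*{Introduction}

Let $F$ be a non-archimedean local field with residue field $\F_q$ of characteristic $p$, and let $G$ be the group of $F$-points of a connected reductive $F$-group. We want to describe the category $\Rep_R(G)$ of smooth $RG$-modules by generators and relations, taking the cuspidal representations of Levi subgroups as given.

For $R=\C$ this problem was treated by Solleveld \cite{Sol}, after work of Bernstein, Roche \cite{Roc} and Heiermann \cite{Hei}. His main result \cite[Theorem B]{Sol} matches the representations of finite length in a Bernstein block with modules over a family of graded Hecke algebras. It matches them with modules over one twisted affine Hecke algebra if a certain 2-cocycle exists. Under a multiplicity one hypothesis he also reaches representations of infinite length \cite[Theorem F]{Sol}. Types yield twisted affine Hecke algebras in depth zero \cite{Mor} and in tame situations \cite{AFMO1,AFMO2}, and the recent preprints \cite{Ty1,Ty2} carry that approach further.

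Less is known for other coefficients. The inner forms of $GL_n$ are understood through \cite{Vig2,MiSe,SeSt}. For general $G$, the blocks at banal primes (those not dividing the pro-order of $G$) are studied in \cite{Vig1,DHKM2}. On the other hand, modulo a prime dividing $q+1$ the principal series of $GL_2(F)$ has cuspidal subquotients, which its Hecke algebra does not see. That leaves two questions:
\begin{itemize}
\item For which rings $R$ is the whole of $\Rep_R(G)$ governed by Hecke algebras?
\item What are those algebras?
\end{itemize}
We answer both, with no hypothesis on $G$ or $p$.\\

\textbf{Main results.}\\
The simply connected cover of the derived group of $G$ is a product of groups $G_i=\mc G_i(F_i)$, with $F_i/F$ finite and $\mc G_i$ absolutely almost simple. Let $q_i$ be the cardinality of the residue field of $F_i$ and let $W_i$ be the relative Weyl group of $G_i$. Let $n(G_i)$ be the least common multiple of the indices $[K:I]$, where $K$ runs through the parahoric subgroups containing an Iwahori subgroup $I$ of $G_i$. We call a prime $\ell\neq p$ \emph{quasi-banal} for $G$ if every isotropic $G_i$ satisfies one of the following:
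\begin{itemize}
\item $G_i$ has no element of order $\ell$;
\item $\ell\nmid n(G_i)$, and the order of $q_i$ modulo $\ell$ is coprime to $|W_i|$.
\end{itemize}
For quasi-split $G$ this just says that $\ell$ divides none of the $n(G_i)$, and for split $G$ that $\ell\nmid|(G/B)(\F_q)|$. The name comes from the case of $GL_n$ \cite{CHT}.

To state a converse we need a class of algebras wide enough to contain the usual candidates. We call an $R$-algebra $A$ \emph{equidimensional} if, for every algebraically closed field $k$ over $R$, the algebra $A\otimes_Rk$ is finite and torsion-free over a central subalgebra which is a finitely generated $k$-domain. Affine Hecke algebras have this property, and so do their twisted extensions by finite groups.

\begin{thmintro}\label{thm:A}
\textup{(see Theorems \ref{thm:dec}, \ref{thm:nogo} and \ref{thm:class})}\\
For a commutative ring $R$ with $p\in R^\times$ the following are equivalent:
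\begin{enumerate}[(i)]
\item every prime that is not invertible in $R$ is quasi-banal for $G$;
\item $\Rep_R(G)$ is the product of the module categories of Hecke algebras described in Theorem \ref{thm:B};
\item $\Rep_R(G)$ is $R$-linearly equivalent to some product of module categories of equidimensional algebras.
\end{enumerate}
\end{thmintro}

For a Levi subgroup $M$, let $M^1$ be the subgroup generated by the compact subgroups. The group $\tW=N_G(M)/M^1$ is a semidirect product $W_{\rm aff}\rtimes\Omega$ with an affine Weyl group $W_{\rm aff}$, so it has a length function $l$.

\begin{thmintro}\label{thm:B}
\textup{(see Theorems \ref{thm:pres}, \ref{thm:dec} and \ref{thm:class})}\\
Assume condition (i). For every conjugacy class of Levi subgroups $M$ and every depth $r$ there is an $RN_G(M)$-module $V$, cuspidal, finitely generated and projective over $M^1$, such that
\[
\Rep_R(G)\simeq\prod\nolimits_{M,r}\Mod\mc H_{M,r},\qquad \mc H_{M,r}=\End_G\big(I_P^G\,\ind_{M^1}^MV\big).
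\]
The ring $E=\End_{M^1}(V)$ is free of finite rank over $R$, and $\mc H_{M,r}$ has a left $E$-basis $\{T_w:w\in\tW\}$ with $T_1=1$ and
\begin{align*}
T_w\,e&=w(e)\,T_w && e\in E,\\
T_wT_{w'}&=c(w,w')\,T_{ww'} && l(ww')=l(w)+l(w'),\\
T_s^2&=c(s,s)+\beta_sT_s && s\text{ a simple reflection}.
\end{align*}
Here $\beta_s\in E$, and the $c(w,w')$ are central units of $E$, given by \eqref{eq:c}.
\end{thmintro}

For $R=\C$ condition (i) is empty. So Theorem \ref{thm:B} needs neither the finite length, nor the 2-cocycle, nor the multiplicity one that occur in \cite{Sol}; Corollary \ref{cor:C} puts this case in the customary form. The point of Theorem \ref{thm:A} is that the description persists over the integers with finitely many primes inverted, beyond the banal range, and that we know exactly which primes must be inverted. The reason is:

\begin{thmintro}\label{thm:C}
\textup{(see Lemma \ref{lem:sep} and Theorem \ref{thm:class})}\\
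A prime $\ell\neq p$ is quasi-banal for $G$ if and only if every irreducible cuspidal $\overline\F_\ell$-representation of every Levi subgroup of $G$ is supercuspidal.
\end{thmintro}

For inner forms of $GL_n$ this follows from \cite{MiSe}, which we use. We do not describe the blocks at the remaining primes: Theorem \ref{thm:A} only says that Hecke algebras cannot describe all of them. Nor do we compute the $\beta_s$ or discuss temperedness.\\

\textbf{Structure of the paper.}\\
Section \ref{sec:int} treats Harish-Chandra's intertwining operators over rings. Such operators are constructed more generally in \cite{Dat1,MoTr}, and the valuation argument in Lemma \ref{lem:unit} is modelled on \cite{Dat1}. In Section \ref{sec:pres} we remove their poles and obtain the presentation. Subtracting a polar part goes back to Bernstein, Lusztig and \cite{Hei}, operators that cross affine hyperplanes appear in \cite{Mor,AFMO1}, and the comparison of bases is the alcove walk argument of \cite{Gor}. We get the braid relations from a degree estimate.

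Section \ref{sec:sep} shows that Theorems \ref{thm:A} and \ref{thm:B} hold with ``quasi-banal'' replaced by the absence of cuspidal subquotients. Section \ref{sec:class} determines when such subquotients are absent. The finiteness theorems of \cite{DHKM1} are used throughout.

\section{Notations}\label{sec:not}

\noindent
$R$: a commutative ring with $p\in R^\times$\\
$\varpi$: a uniformizer of $F$\\
$A_0$: a maximal split torus of $G$, with Weyl group $W_0$\\
$K_0$: a special maximal compact subgroup in good position with respect to $A_0$\\
$M\supset A_0$: a Levi subgroup, with maximal split central torus $A_M$\\
$N=N_G(M)$, $\quad\Lambda=M/M^1$, $\quad W=N/M$, $\quad\tW=N/M^1$\\
$Z=\{\nu(\varpi^2):\nu\in X_*(A_M)\}$, a normal subgroup of $N$, of finite index in $\Lambda$\\
$P=MU_P$: a parabolic subgroup, with opposite $\bar P$\\
$\Sigma(P)$: the reduced roots of $A_M$ in $U_P$\\
$U_\alpha$, $M_\alpha$: the root subgroup and the Levi subgroup attached to a reduced root $\alpha$\\
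$I_P^G$, $\pi\mapsto\pi_{U_P}$: unnormalized parabolic induction and Jacquet restriction\\
$\Pi_P(V)=I_P^G\,\ind_{M^1}^MV$, for a smooth $M^1$-module $V$\\
$e_K$: the averaging idempotent of a pro-$p$ group $K$\\
$\Mod A$: the category of right $A$-modules\\

As $K_0$ contains representatives for $W$, we have $\tW=\Lambda\rtimes W$. This group acts by affine maps on $\mf a=\Lambda\otimes\mathbb R$, and roots are linear forms on $\mf a$. Let $h_\alpha$ be the generator of $(M\cap M_\alpha^1)/M^1$ with $\alpha(h_\alpha)>0$. Let $z_\alpha$ be the square of the generator of $Z\cap M_\alpha^1$ on which $\alpha$ is positive. The set
\[
\mc R_\alpha=\big((N\cap M_\alpha^1)/M^1\big)\setminus\Lambda
\]
is empty or a coset of $\langle h_\alpha\rangle$. Each $s\in\mc R_\alpha$ is the reflection in a hyperplane $H_s$ on which $\alpha$ is constant. These hyperplanes, for all $\alpha$, form a locally finite $\tW$-stable family, and the reflections generate an affine Weyl group $W_{\rm aff}$. A point $x\in\mf a$ is \emph{generic} if it lies on no $H_s$. Given such a point, $\tW=W_{\rm aff}\rtimes\Omega$ with $\Omega$ the stabilizer of the alcove of $x$, and $l(w)$ is the number of hyperplanes separating $x$ from $wx$.

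A representation of $M$ or $M^1$ is \emph{cuspidal} if all its proper Jacquet modules vanish. We use the following known results.

\begin{enumerate}[(R1)]
\item \cite[Corollaries 1.3--1.5]{DHKM1} The functor $I_P^G$ is left adjoint to $\pi\mapsto\pi_{U_{\bar P}}$, twisted by the modulus character. In particular
\begin{equation}\label{eq:adj}
\Hom_G(\Pi_P(V),\pi)=\Hom_{M^1}(V,\pi_{U_{\bar P}}).
\end{equation}
For Noetherian $R$, finitely generated smooth modules are Noetherian, $I_P^G$ preserves projectivity and finite generation, and Jacquet functors preserve admissibility.
\item \cite[Appendix A]{Dat2} The category $\Rep_R(M)$ is the product of its subcategories of depth $r$. Each of them is generated by the fixed vectors of one open pro-$p$ subgroup. The depth is detected on compact open subgroups, so it makes sense for $M^1$-modules, and it is preserved by $N$.
\item \cite[Chapter II]{Vig1} Matrix coefficients of cuspidal $M^1$-modules have compact support. A finitely generated cuspidal $M^1$-module is admissible, and over a field it has finite length. Over a field of characteristic zero it is semisimple and projective.
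\end{enumerate}

By Frobenius reciprocity, a cuspidal $M^1$-module has no nonzero map to a properly induced representation of $M$. For $X\in\Rep_R(M)$, let $X^{\rm ind}$ be the sum of the images of the counits in (R1), over the proper standard parabolic subgroups of $M$. The counit for $Q$ becomes surjective on $U_{\bar Q}$-coinvariants, so
\begin{equation}\label{eq:Xind}
X/X^{\rm ind}\text{ is cuspidal.}
\end{equation}

\section{Intertwining operators}\label{sec:int}

Let $V$ be a smooth $R[N/Z]$-module which is cuspidal and finitely generated over $M^1$. The group $\tW$ acts on $E=\End_{M^1}(V)$ by conjugation. In Sections \ref{sec:int} and \ref{sec:pres}, $P,Q,Q'$ are parabolic subgroups with Levi factor $M$. We realize $\Pi_P=\Pi_P(V)$ as the smooth functions $f:G\to V$ which satisfy $f(mug)=mf(g)$ for $m\in M^1$, $u\in U_P$, and have compact support modulo $M^1U_P$. Restriction of functions to $M$ is denoted by $\res$.

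\subsection{The operators $J_{Q|P}$}\

We normalize Haar measures on unipotent groups by giving the intersection with $K_0$ volume one. Conjugation by $w\in\tW$ maps $U_P$ to $U_{wP}$ and multiplies volumes by some $\delta_P(w)\in q^\Z$. The ratio $\delta_Q(w)/\delta_P(w)$ is the square of the analogous factor for $U_Q\cap U_{\bar P}$. Hence the parity $\epsilon(w)\in\{0,1\}$ of $\log_q\delta_P(w)$ is independent of $P$. For a representative $n\in N$ of $w$ we define
\[
\lambda(w):\Pi_P\to\Pi_{wP},\qquad (\lambda(w)f)(g)=\big(q^{\epsilon(w)}\delta_P(w)\big)^{1/2}\,n\,f(n^{-1}g).
\]
Then $\lambda(w)\lambda(w')=q^{\epsilon(w)\epsilon(w')}\lambda(ww')$ and $\lambda(w)e=w(e)\lambda(w)$. So the crossed product
\[
\cD=\bigoplus\nolimits_{w\in\tW}E\lambda(w)=\bigoplus\nolimits_{v\in W}\cD_v
\]
acts on $\bigoplus_P\Pi_P$. By Frobenius reciprocity and the finite generation of $V$, the functor $I_P^G$ identifies $\End_M(\ind_{M^1}^MV)$ with $\cD_1$.

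For $z\in Z$ we abbreviate $\lambda(z)$ to $z$. Let $\mc S\subset R[Z]$ be the multiplicative set generated by the $1-z$ with $z\neq1$. It acts injectively on $\cD$ and on $\Pi_P$, and we put $\cD'=\mc S^{-1}\cD$, $\Pi'_P=\mc S^{-1}\Pi_P$. An operator $\Pi'_P\to\Pi'_Q$ is \emph{regular} if it maps $\Pi_P$ into $\Pi_Q$.

The map $U_{\bar P}\to M^1U_P\backslash G$ is proper, so for $f\in\Pi_P$ the integral
\[
J_{Q|P}f(g)=\int_{U_Q\cap U_{\bar P}}f(ug)\,du
\]
is a finite sum. The function $J_{Q|P}f$ transforms like the elements of $\Pi_Q$, but its support may be larger. The normalization of $\lambda$ gives
\begin{equation}\label{eq:dJ}
d\,J_{Q|P}=J_{vQ|vP}\,d\qquad d\in\cD_v .
\end{equation}

Put $\dist(Q,P)=\dim(U_Q\cap U_{\bar P})$, a $W$-invariant metric. List the elements $v_1,v_2,\dots$ of $W$ so that $\dist(v_i^{-1}Q,P)$ decreases. The maps $\phi_i=\res\circ\lambda(v_i)J_{v_i^{-1}Q|P}$ factor through $X=(\Pi_P)_{U_Q}$. Since $V$ is cuspidal, only the double cosets $Pv_i^{-1}Q$ contribute to the geometric lemma \cite[\S5]{BeZe}, \cite{Vig1}. It provides a filtration $0=X_0\subset X_1\subset\dots\subset X_{|W|}=X$ with
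\begin{equation}\label{eq:geom}
\phi_i(X_{i-1})=0,\qquad \phi_i:X_i/X_{i-1}\xrightarrow{\ \sim\ }\ind_{M^1}^MV .
\end{equation}

\begin{lem}\label{lem:polar}
Suppose that $\Sigma(P)\setminus\Sigma(Q)=\{\alpha\}$.
\enuma{
\item $(1-z_\alpha)J_{Q|P}$ maps $\Pi_P$ into $\Pi_Q$.
\item There are $b_s\in E$ for $s\in\mc R_\alpha$, depending only on $\alpha$ and with $b_{z_\alpha s}=b_s$, which have the following property. If $s$ runs through any set of representatives for $\langle z_\alpha\rangle\backslash\mc R_\alpha$, then $(1-z_\alpha)J_{Q|P}-\sum_sb_s\lambda(s)$ maps $\Pi_P$ into $(1-z_\alpha)\Pi_Q$.}
\end{lem}
\begin{proof}
All these operators are parabolically induced from $M_\alpha$, so we may assume $G=M_\alpha$ and $Q=\bar P$. By the Iwasawa decomposition both claims can be checked after composing with $\res$. If $W=1$, then $X=X_1$, $\mc R_\alpha$ is empty and $J_{Q|P}(\Pi_P)\subset\Pi_Q$. So let $W=\{1,s_\alpha\}$. Then $\phi_1=\res\circ J_{Q|P}$ and $\phi_2=\res\circ\lambda(s_\alpha)$.

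(a) Write $z_\alpha=z^2$ with $z\in Z$. Let $\rho$ be right translation by $z$ on $X$, multiplied by $\delta_Q(z)^{-1/2}$. We have
\[
\phi_1\rho=z^{-1}\phi_1,\quad\phi_1z=z\phi_1,\qquad \phi_2\rho=z^{-1}\phi_2=\phi_2z .
\]
So $\rho-z$ maps $X$ into $\ker\phi_2=X_1$, and $(z^{-1}-z)\phi_1(X)\subset\ind_{M^1}^MV$.

(b) Modulo $(1-z_\alpha)\ind_{M^1}^MV$, the map $(1-z_\alpha)\phi_1$ vanishes on $X_1$. Therefore it is the composition of $\phi_2$ with an $M$-map
\[
\ind_{M^1}^MV\to\ind_{M^1}^MV\big/(1-z_\alpha)\ind_{M^1}^MV .
\]
The projection onto this quotient splits over $M^1$, so that $M$-map lifts to $\cD_1$. Thus there is a $\beta\in\cD_{s_\alpha}$ such that $(1-z_\alpha)J_{Q|P}-\beta$ maps $\Pi_P$ into $(1-z_\alpha)\Pi_Q$. Supports of functions give a grading by $G/G^1$, for which $J_{Q|P}$ and $z_\alpha$ have degree zero. We may replace $\beta$ by its part of degree zero, which is supported on $\mc R_\alpha$. Finally, we are free to change $\beta$ modulo $(1-z_\alpha)\cD_{s_\alpha}$.
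\end{proof}

Let $P=P_0,\dots,P_n=Q$ be a minimal gallery, crossing the roots $\alpha_1,\dots,\alpha_n$. By Lemma \ref{lem:polar}.a and Fubini's theorem,
\begin{equation}\label{eq:gallery}
J_{Q|P}=J_{P_n|P_{n-1}}\cdots J_{P_1|P_0}
\end{equation}
on $\prod_i(1-z_{\alpha_i})\Pi_P$, and both sides map this space into $\Pi_Q$. Hence $J_{Q|P}$ extends to a map $\Pi'_P\to\Pi'_Q$, for which \eqref{eq:dJ} and \eqref{eq:gallery} hold.

\begin{lem}\label{lem:tri}
\enuma{
\item Let $A=\sum_id_iJ_{v_i^{-1}Q|P}$ with $d_i\in\cD'_{v_i}$, and let $d_i$ be the first nonzero coefficient. Then $A\neq0$. If $A$ is regular, then $d_i\in\cD$.
\item Let $A_i$, for $1\le i\le|W|$, be regular operators of this form, with first nonzero term $\lambda(v_i)J_{v_i^{-1}Q|P}$. They form a basis of the left $\cD_1$-module $\Hom_G(\Pi_P,\Pi_Q)$.}
\end{lem}
\begin{proof}
(a) By \eqref{eq:geom}, $\res\circ A$ equals $d_i\lambda(v_i)^{-1}\phi_i$ on $X_i$. So it is nonzero. If $A$ is regular, then $d_i\lambda(v_i)^{-1}$ preserves $\ind_{M^1}^MV$, and hence lies in $\cD_1$.

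(b) Frobenius reciprocity identifies $\Hom_G(\Pi_P,\Pi_Q)$ with $\Hom_M(X,\ind_{M^1}^MV)$. An element of the latter that vanishes on $X_{i-1}$ agrees on $X_i$ with $\res\circ dA_i$, for a unique $d\in\cD_1$. Now use induction on $i$.
\end{proof}

\subsection{Integrality of the $j$-function}\

Let $M$ be maximal in $G$, write $z_\alpha=h_\alpha^m$, and let $\sigma$ be an irreducible cuspidal complex representation of $M/Z$. Through $q^{-\epsilon/2}\lambda$, the space $\Pi_P(\sigma)$ is a $\C[\Lambda]$-module. Its fibres are the normalized inductions of the unramified twists $\sigma\otimes\chi$. On these $J_{P|\bar P}J_{\bar P|P}$ is a scalar $j_\sigma(t)$, a rational function of $t=\chi(h_\alpha)$ \cite[\S IV.3]{Wal}. Up to a constant it is the inverse of Harish-Chandra's $\mu$-function. Silberger's formula \cite[Theorem 1.6]{Sil}, see also \cite[Proposition 1.6]{Hei}, implies
\begin{equation}\label{eq:sil}
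j_\sigma(0)=j_\sigma(\infty)=:a(\sigma)\in\C^\times .
\end{equation}
This number does not change under unramified twists. With Lemma \ref{lem:polar}.a we see that $(1-t^m)^2j_\sigma(t)$ is a polynomial of degree $2m$, whose two extreme coefficients equal $a(\sigma)$.

\begin{lem}\label{lem:unit}
Let $\ell\neq p$ and identify $\C$ with $\overline\Q_\ell$. Then $a(\sigma)$ and all zeros of $j_\sigma$ are $\ell$-adic units.
\end{lem}
\begin{proof}
By \cite[\S II.4]{Vig1}, $\sigma$ has an admissible lattice over the integers $\mf o\ni\sqrt q$ of a finite extension of $\Q_\ell$. Lemma \ref{lem:polar}.a for this lattice shows that the above polynomial has coefficients in $\mf o$. So it suffices to prove $a(\sigma)\in\mf o^\times$.

Suppose not. Then the polynomial vanishes at a nonzero nonunit $t_0$ of a complete discrete valuation ring $\mf o'$ over $\mf o$. Indeed, if its reduction is zero we take power series over the residue field, and otherwise it has a root of positive valuation. After enlarging $\mf o'$, there is a character $\chi$ of $\Lambda/(Z\cap A_G)$ with values in its fraction field, such that $\chi(h_\alpha)=t_0$. Put $\tau=\sigma\otimes\chi$, and let $i_P\tau$, $i_{\bar P}\tau$ be the normalized inductions. The operators $J$ specialize to maps between them, and their compositions are zero.

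Take $z=z_\alpha^{\pm1}$ with $|\chi(z)|<1$, and label the two parabolic subgroups so that $z$ contracts $U_P$. Let $\pi\subset i_P\tau$ be the image of $J_{P|\bar P}$. It is nonzero by \eqref{eq:geom}, so $\pi_{U_P}\neq0$. Up to units, $z$ acts on the first piece of $(i_P\tau)_{U_{\bar P}}$ by $\chi(z)$, and on the second piece (if there is one) by $\chi(z)^{-1}$. The map $\res\circ J_{\bar P|P}$ kills $\pi$ and is injective on the first piece. Hence $z^{-1}$ acts on $\pi_{U_{\bar P}}$ with eigenvalues of absolute value $<1$. The same holds for $z$ on $\pi_{U_P}$: by conjugation if $|W|=2$, and because $(i_P\tau)_{U_P}$ is a twist of $\tau$ by $\delta_P^{1/2}$ if $W=1$. The Jacquet modules of $\pi$ vanish for the other classes of maximal parabolic subgroups.

For each standard maximal parabolic subgroup $P_i=M_iU_i$, pick $a_i\in A_{M_i}\cap G^1$ contracting $U_i$. Let $K$ be a small pro-$p$ group with an Iwahori decomposition. The operators $e_Ka_ie_K$ on $\pi^K$ multiply like the $a_i$, and their nonzero eigenvalues are eigenvalues of $a_i$ on $\pi_{U_i}$ \cite[\S4.1]{Cas}. So their powers are bounded. By the Cartan decomposition, all matrix coefficients of $\pi$ are bounded.

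Consequently any vector of $\pi$ generates an admissible $\mf o'G$-module $\mc L$. Choose one with nonzero image in $\pi_{U_P}$. By (R1), $\mc L_{U_P}$ is admissible. As $z$ acts invertibly on it, $z$ has a unit eigenvalue on $\pi_{U_P}$. This is a contradiction.
\end{proof}

We return to an arbitrary Levi subgroup $M$.

\begin{prop}\label{prop:j}
Suppose that $R\subset\Q$ and that $V$ is torsion-free. Let $\Sigma(P)\setminus\Sigma(Q)=\{\alpha\}$. Then $J_{P|Q}J_{Q|P}$ is an element $j_\alpha\in\cD'_1$ that depends only on $\alpha$. There is a central unit $a_\alpha\in E$ such that, with $z_\alpha=h_\alpha^m$,
\[
(1-z_\alpha)(1-z_\alpha^{-1})(j_\alpha-a_\alpha)\in\sum\nolimits_{|i|<m}E\lambda(h_\alpha^i).
\]
\end{prop}
\begin{proof}
We may assume $G=M_\alpha$. By (R3), $V\otimes\C$ is a finite direct sum of irreducible cuspidal representations $\sigma$ of $M/Z$. On each $\Pi_P(\sigma)$, the regular operator $(1-z_\alpha)(1-z_\alpha^{-1})J_{P|Q}J_{Q|P}$ is a linear combination of the $\lambda(h_\alpha^i)$ with $|i|\le m$, with both extreme coefficients equal to $-a(\sigma)$. It preserves $\Pi_P(V)$, so its coefficients lie in $E$. Let $-a_\alpha$ be the extreme one. It is central, because $a(\sigma)$ depends only on $\sigma|_{M^1}$.

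The $R$-module $E$ is free of finite rank by (R3). By Lemma \ref{lem:unit}, multiplication by $a_\alpha$ on $E$ has a determinant that is an $\ell$-adic unit for all $\ell\neq p$. So $a_\alpha$ is invertible.
\end{proof}

From \eqref{eq:gallery} and Proposition \ref{prop:j} we get, by induction along a gallery from $Q$ to $Q'$,
\begin{equation}\label{eq:JJ}
J_{Q'|Q}J_{Q|P}=\Big(\prod j_\alpha\Big)J_{Q'|P},\qquad\alpha\in\big(\Sigma(P)\cap\Sigma(Q')\big)\setminus\Sigma(Q).
\end{equation}
We write $a(Q',Q,P)$ for the product of the $a_\alpha$ over the same set of roots.

\section{The Hecke algebra}\label{sec:pres}

In this section $R\subset\Q$ and $V$ is torsion-free.

\subsection{Operators without poles}\

Fix a generic $x\in\mf a$. Let $\xi$ be a linear form on $\mf a$ that is injective on $\Lambda$. For $d=\sum_we_w\lambda(w)\in\cD_v$ we put
\[
\val_\xi(d)=\min\{\xi(wx-x):e_w\neq0\},\qquad\val_\xi(0)=\infty .
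\]
Since $ww'x-x=(wx-x)+v(w'x-x)$ for $w\in\Lambda v$, we have
\[
\val_\xi(dd')\ge\val_\xi(d)+\val_{\xi\circ v}(d'),
\]
with equality if $d$ or $d'$ lies in $\mc S$. So $\val_\xi$ extends to every $\cD'_v$, with the same inequality. We call $d\in\cD'_v$ \emph{bounded} if $\val_\xi(d)\ge0$ for all $\xi$, and \emph{small} if $\val_\xi(d)>0$ for all $\xi$. Comparing $\xi$ with $-\xi$, we see that
\begin{equation}\label{eq:liouville}
\text{a small element of }\cD_v\text{ is zero.}
\end{equation}
By Proposition \ref{prop:j}, $j_\alpha-a_\alpha$ is small. So is
\[
\Phi^x_\alpha=(1-z_\alpha)^{-1}\sum\nolimits_{s\in\mc R_\alpha,\ 0<\alpha(sx-x)<\alpha(z_\alpha)}b_s\lambda(s),
\]
because each $sx-x$ in this sum lies strictly between $0$ and $z_\alpha$. When $x$ crosses $H_s$, the element $\Phi^x_\alpha$ changes by $\pm b_s\lambda(s)$.

We call an operator $\sum_vd_vJ_{v^{-1}Q|P}$ bounded or small if all $d_v\in\cD'_v$ are so. By \eqref{eq:dJ} and \eqref{eq:JJ}, a composition of bounded operators is bounded, and it is small if one factor is small. Lemma \ref{lem:tri}.a and \eqref{eq:liouville} give
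\begin{equation}\label{eq:small}
\text{a small regular operator is zero.}
\end{equation}

\begin{prop}\label{prop:Theta}
There is a unique regular operator $\Theta^x_{Q|P}$ such that $\Theta^x_{Q|P}-J_{Q|P}$ is small. It has the following properties.
\enuma{
\item It commutes with $E$, and $\lambda(w)\Theta^x_{Q|P}=\Theta^{wx}_{wQ|wP}\lambda(w)$ for $w\in\tW$.
\item $\Theta^x_{Q'|Q}\Theta^x_{Q|P}=a(Q',Q,P)\Theta^x_{Q'|P}$. In particular $\Theta^x_{Q|P}:\Pi_P\to\Pi_Q$ is an isomorphism.
\item $\Theta^x_{Q|P}=\Theta^y_{Q|P}$, unless $x$ and $y$ are separated by an $H_s$ with $s\in\mc R_\alpha$ and $\alpha\in\Sigma(P)\setminus\Sigma(Q)$.
\item $\Theta^x_{Q|P}-J_{Q|P}$ involves only $J_{v^{-1}Q|P}$ with $\dist(v^{-1}Q,P)<\dist(Q,P)$.}
\end{prop}
\begin{proof}
Uniqueness is \eqref{eq:small}. For adjacent $P,Q$ we take $J_{Q|P}-\Phi^x_\alpha$, which is regular by Lemma \ref{lem:polar}.b. In general we compose these along a minimal gallery. The result has the required form by \eqref{eq:gallery}.

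(a) The commutator with an element of $E$ is small and regular, so it vanishes. Conjugation by $\lambda(w)$ turns smallness for $x$ into smallness for $wx$, so the second claim follows from uniqueness.

(b) By \eqref{eq:JJ} the difference of the two sides is small and regular.

(c) This is clear from the construction.

(d) Expand the product along the gallery. Every term other than $J_{Q|P}$ contains fewer of the operators $J_{P_i|P_{i-1}}$. Now use \eqref{eq:dJ}, \eqref{eq:JJ} and the triangle inequality for $\dist$.
\end{proof}

\subsection{The operators $T_w$}\

Fix $P$, and define
\begin{equation}\label{eq:c}
c(w,w')=q^{\epsilon(w)\epsilon(w')}\,a(P,wP,ww'P).
\end{equation}

\begin{thm}\label{thm:pres}
The algebra $\mc H=\End_G(\Pi_P)$ has a left $E$-basis $\{T_w:w\in\tW\}$ which satisfies the relations in Theorem \ref{thm:B}. Moreover $\mc H$ is equidimensional.
\end{thm}
\begin{proof}
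For generic $x,y$ we define automorphisms of $\Pi_P$:
\[
\theta^Q_{y,x}=(\Theta^y_{Q|P})^{-1}\Theta^x_{Q|P},\qquad B^x_w=\Theta^{wx}_{P|wP}\lambda(w)=\lambda(w)\Theta^x_{w^{-1}P|P}.
\]
Parts (a) and (b) of Proposition \ref{prop:Theta} give
\[
B^y_w\,\theta^Q_{y,x}=\theta^{wQ}_{wy,wx}\,B^x_w,\qquad B^{w'x}_wB^x_{w'}=c(w,w')B^x_{ww'} .
\]
Now fix $x$ and put $T^Q_w=\theta^Q_{x,wx}B^x_w$. Then $T^Q_we=w(e)T^Q_w$, and for all $w,w'$
\begin{equation}\label{eq:TQ}
T^Q_w\,T^{w^{-1}Q}_{w'}=c(w,w')\,T^Q_{ww'} .
\end{equation}
Let $\Sigma_w$ be the set of roots $\alpha$ for which some $H_s$ with $s\in\mc R_\alpha$ separates $x$ from $wx$. If $\Sigma(Q)\cap\Sigma_w=\Sigma(Q')\cap\Sigma_w$, then $\Theta^x_{Q'|Q}=\Theta^{wx}_{Q'|Q}$ by Proposition \ref{prop:Theta}.c. Hence $T^Q_w=T^{Q'}_w$ by Proposition \ref{prop:Theta}.b. We say that $Q$ is adapted to $w$ if $\alpha(wx-x)>0$ for all $\alpha\in\Sigma(Q)\cap\Sigma_w$, and we put $T_w=T^Q_w$ for any such $Q$.

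\emph{Braid relations.} If $l(ww')=l(w)+l(w')$, no hyperplane is crossed twice on the way from $x$ via $wx$ to $ww'x$. So if $Q$ is adapted to $ww'$, then $Q$ is adapted to $w$ and $w^{-1}Q$ is adapted to $w'$. Apply \eqref{eq:TQ}.

\emph{Quadratic relations.} Let $s$ be a simple reflection. Choose $Q$ adapted to $s$ and adjacent to $Q'=sQ$. Put $C=\Theta^x_{Q'|Q}\Theta^x_{Q|P}$. With Proposition \ref{prop:Theta} we compute
\begin{align*}
C(T^Q_s-T^{Q'}_s)&=\big(\Theta^x_{Q'|Q}-\Theta^{sx}_{Q'|Q}\big)\Theta^{sx}_{Q|P}B^x_s\\
&=\pm b_s\lambda(s)\Theta^{sx}_{Q|P}\Theta^{sx}_{P|sP}\lambda(s)=\pm q^{\epsilon(s)}b_s\Theta^x_{Q'|sP}\Theta^x_{sP|P}.
\end{align*}
The last expression is $b_sC$ times a central unit of $E$. So $T_s-T^{Q'}_s=\beta_s$, where $\beta_s$ is $b_s$ times such a unit. By \eqref{eq:TQ}, $T^{Q'}_sT_s=c(s,s)$. Therefore $T_s^2=c(s,s)+\beta_sT_s$.

\emph{Basis.} By Lemma \ref{lem:tri}.b and Proposition \ref{prop:Theta}.d, the $B^x_v$ with $v\in W$ form a $\cD_1$-basis of $\mc H$. Hence the $B^x_w=T^P_w$ with $w\in\tW$ form an $E$-basis. Take a reduced expression $w=s_1\cdots s_n\omega$ with $\omega\in\Omega$. By \eqref{eq:TQ}, $T^P_w$ is a unit of $E$ times a product of factors $T_{s_i}$ or $T_{s_i}-\beta_{s_i}$, followed by $T_\omega$. By the relations just proved,
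\[
T^P_w\in E^\times T_w+\sum\nolimits_{l(u)<l(w)}ET_u .
\]
So the $T_w$ form a basis as well.

Finally, $\mc H$ is free of finite rank over $R[Z]$. The ring $R[Z]^W$ commutes with $\cD'$ and with all $J_{Q|P}$, so it is central. For a field $k$ over $R$ we have $R[Z]^W\otimes_Rk=k[Z]^W$, and $\mc H\otimes_Rk$ is finite and torsion-free over this domain.
\end{proof}

\section{Separating primes}\label{sec:sep}

Consider the following property of a ring $R$:
\begin{itemize}
\item[(S)] for every Levi subgroup $L$ of $G$, every proper parabolic subgroup $Q$ of $L$ and every smooth $R$-representation $\tau$ of its Levi factor, $I_Q^L\tau$ has no nonzero cuspidal subquotient.
\end{itemize}
For a field it depends only on the characteristic, by extension and restriction of scalars. It holds in characteristic zero, by (R3). We call a prime $\ell\neq p$ \emph{separating} for $G$ if (S) holds for fields of characteristic $\ell$. Part (a) below is a case of a theorem of Dat \cite{Dat3}, with a proof based on \cite{DHKM1}.

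\begin{lem}\label{lem:sep}
\enuma{
\item A prime $\ell\ne p$ is separating if and only if every irreducible cuspidal $\overline\F_\ell$-representation of every Levi subgroup is supercuspidal, that is, not a subquotient of an $I_Q^L\tau$ with $Q$ proper and $\tau$ irreducible.
\item Let $R\subset\Q$. If all primes that are not invertible in $R$ are separating, then $R$ has property (S).}
\end{lem}
\begin{proof}
If (S) fails, there is a simple cuspidal $\sigma$ inside a quotient $Y$ of $X=I_Q^L\tau$, and we may take $\tau$ finitely generated. Then $X$ is Noetherian by (R1).

(a) Over $\overline\F_\ell$, a finitely generated smooth module is admissible over the image of the Bernstein centre, and that image is a finitely generated algebra \cite[Theorem 1.2]{DHKM1}. Let $\mf Z_X$ and $\mf Z_\tau$ be these images for $X$ and $\tau$, and let $\mf m\subset\mf Z_X$ be the annihilator of $\sigma$. By the Artin--Rees lemma, $\sigma\cap\mf m^nY=0$ for some $n$. The algebra $\End_L(X)$ is finite over $\mf Z_X$. Hence the preimage $\mf b\subset\mf Z_\tau$ of $\mf m^n\End_L(X)$ has finite codimension. Now $\sigma$ is a subquotient of $X/\mf bX=I_Q^L(\tau/\mf b\tau)$, and $\tau/\mf b\tau$ has finite length. So $\sigma$ is not supercuspidal. The converse is trivial.

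(b) If $\sigma$ is a $\Q$-vector space, tensoring with $\Q$ gives a contradiction. Otherwise $\sigma$ is killed by a prime $\ell\notin R^\times$. The $\ell$-power torsion of $Y$ is killed by some $\ell^n$, so $\sigma\cap\ell^nY=0$. Then $\sigma$ is a subquotient of some $I_Q^L(\ell^i\tau/\ell^{i+1}\tau)$, again a contradiction.
\end{proof}

\begin{thm}\label{thm:dec}
Suppose that all primes that are not invertible in $R$ are separating. Then the conclusions of Theorem \ref{thm:B} hold, and the algebras $\mc H_{M,r}$ are equidimensional.
\end{thm}
\begin{proof}
Let $R_0\subset\Q$ be generated by the inverses of the primes that are invertible in $R$. For finitely generated projective modules, endomorphism rings commute with base change. So it suffices to treat $R=R_0$, which has property (S) by Lemma \ref{lem:sep}.b.

For $X\in\Rep_R(M)$, let $X^{\rm c}$ be the kernel of $X\to\bigoplus_QI_Q^M(X_{U_Q})$, where $Q$ runs through the proper standard parabolic subgroups. It is cuspidal, and so is $X/X^{\rm ind}$ by \eqref{eq:Xind}. By (S), neither $X/X^{\rm c}$ nor $X^{\rm ind}$ has a nonzero cuspidal subquotient. Hence $X=X^{\rm c}\oplus X^{\rm ind}$.

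Let $K\subset M^1$ be an open pro-$p$ subgroup as in (R2), for depth $r$. Define $V=V_{M,r}$ as the cuspidal depth $r$ part of the $M$-module $\ind_K^{N/Z}R$. It is $N$-stable. Over $M^1$ it is finitely generated and projective, and in particular torsion-free. It has a nonzero $M^1$-map to every nonzero cuspidal $M$-module of depth $r$.

The modules $\Pi_P(V_{M,r})$ are finitely generated and projective, by (R1), and independent of $P$, by Proposition \ref{prop:Theta}.b. Every nonzero $\pi\in\Rep_R(G)$ has a nonzero cuspidal Jacquet module, so by \eqref{eq:adj} they generate $\Rep_R(G)$.

They are also pairwise orthogonal. Indeed, by the geometric lemma $\Pi_{P'}(V_{M',r'})_{U_{\bar P}}$ is filtered by properly induced representations if $M'$ is not conjugate to $M$. If $M'=M$, it is filtered by copies of $\ind_{M^1}^MV_{M,r'}$. So by \eqref{eq:adj} it receives no nonzero map from $V_{M,r}$, unless $(M',r')=(M,r)$.

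This gives the product decomposition, and Theorem \ref{thm:pres} describes the factors.
\end{proof}

The next by-product serves to compare Theorem \ref{thm:B} with \cite[Theorems B and F]{Sol} and with the results on types quoted in the introduction.

\begin{cor}\label{cor:C}
Let $\sigma_1$ be an irreducible cuspidal complex representation of $M^1$. Its stabilizer in $\tW$ has the form $W_1\rtimes\Omega_1$, with $W_1$ an affine Weyl group, and
\[
\End_G(\Pi_P(\sigma_1))\cong\mc H(W_1,q_1)\rtimes\C[\Omega_1,\natural]
\]
for a parameter function $q_1$ and a 2-cocycle $\natural$, both with values in $\C^\times$.
\end{cor}
\begin{proof}
Write $\sigma_1=e(V_{M,r}\otimes\C)$ for an idempotent $e$ of the complexified ring $E$. The space $eE\lambda(w)e$ has dimension one if $w$ stabilizes $\sigma_1$, and is zero otherwise. The element $b_s\lambda(s)$ is a difference of two operators $\Theta$, so it commutes with $e$. Keep only the hyperplanes $H_s$ with $b_s\lambda(s)e\neq0$. These $s$ stabilize $\sigma_1$ and generate a normal subgroup $W_1$ of the stabilizer. On $\Pi_P(\sigma_1)$, the operators $\Theta^x$ jump only at these hyperplanes.

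The proof of Theorem \ref{thm:pres} now applies to this smaller family, with $\lambda(w)$ replaced by a basis vector of $eE\lambda(w)e$. It yields a basis $T_w$ which satisfies the braid relations up to nonzero scalars, and $T_s^2\in\C^\times+\beta_sT_s$ with $\beta_s\neq0$. Rescale so that $\beta_s=1$. If $T_wT_sT_w^{-1}$ is a multiple of $T_{s'}$, the quadratic relations force it to equal $T_{s'}$. Hence the $T_s$ satisfy the braid relations exactly, and $\Omega_1$ permutes them. A second rescaling brings the quadratic relations into their standard form.
\end{proof}

\begin{thm}\label{thm:nogo}
Suppose that $\Rep_R(G)$ is $R$-linearly equivalent to $\prod_i\Mod A_i$, with all $A_i$ equidimensional. Then every prime $\ell\notin R^\times$ is separating.
\end{thm}
\begin{proof}
By base change we may assume that $R=k$ is an algebraically closed field of characteristic $\ell$. Then $A_i$ is finite and torsion-free over a central domain $C_i$. Let $\Rep_d$ be the product of the factors with $\dim C_i=d$. We claim that
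\begin{equation}\label{eq:dim}
\Pi_P(V)\in\Rep_{\dim A_M}\quad\text{for every cuspidal }M^1\text{-module }V.
\end{equation}
By (R3) we may assume that $V$ is irreducible. A matrix coefficient embeds it in some $\ind_K^{M^1}k$ with $K$ pro-$p$. So by (R1), $\Pi_P(V)$ is a finitely generated submodule of a projective module. Let $X_i\neq0$ be its component in the $i$-th factor. Then $X_i$ is torsion-free over $C_i$, and $\End(X_i)$ is a finite module over its subring $C_i$.

On the other hand $Z$ acts on $\Pi_P(V)$ by left translations. The fixed vectors of any open pro-$p$ subgroup form a free $k[Z]$-module of finite rank. Hence $\End(X_i)$ is also a finite left module over a subring $k[Z]$. Gelfand--Kirillov dimension is invariant under finite extensions \cite[Proposition 5.5]{KrLe}, so $\dim C_i=\dim A_M$. This proves \eqref{eq:dim}.

Suppose now that $I_Q^L\tau$ has a nonzero cuspidal subquotient $\sigma$, with $Q$ proper. Let $P_L$ be a parabolic subgroup of $G$ with Levi factor $L$, and put $Q'=QU_{P_L}$. The module $I_{P_L}^G\sigma$ is a quotient of $\Pi_{P_L}(\sigma)$, so it lies in $\Rep_{\dim A_L}$. It is a subquotient of $I_{Q'}^G\tau$, which therefore has a nonzero direct summand $\pi\in\Rep_{\dim A_L}$. By (R1), the Jacquet module of $\pi$ for the opposite of $Q'$ is nonzero. So $\pi$ has a nonzero cuspidal Jacquet module on a Levi subgroup $M\subsetneq L$. By \eqref{eq:adj} it receives a nonzero map from some $\Pi_P(V)$ with $V$ cuspidal. As $\dim A_M>\dim A_L$, this contradicts \eqref{eq:dim}.
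\end{proof}

\section{Classification of the separating primes}\label{sec:class}

\begin{thm}\label{thm:class}
A prime $\ell\neq p$ is separating for $G$ if and only if it is quasi-banal for $G$.
\end{thm}

Together with Section \ref{sec:sep}, this proves Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}. From now on $k=\overline\F_\ell$.

\subsection{Reduction to three cases}\

\begin{lem}\label{lem:red}
\enuma{
\item If $\ell$ is separating for all isotropic $G_i$, then it is separating for $G$.
\item If $\ell$ is separating for $G$, then it is separating for the adjoint group of every $G_i$.
\item Let $D$ be a division algebra. If $\ell$ is separating for $GL_m(D)$, then it is separating for $SL_m(D)$.}
\end{lem}
\begin{proof}
(a) In a counterexample to (S) we may take $Q$ maximal in $L$. Then $Q$ differs from $L$ in one isotropic factor $G_i$ only. Pull back to the preimage $L_i$ of $L$ in $G_i$. This preserves cuspidality, and it turns $I_Q^L$ into $I_{Q_i}^{L_i}$ because $Q_i\backslash L_i=Q\backslash L$.

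(b) In the same way, pull back a counterexample to the Levi subgroup of $G$ that lies over the given one and is minimal in the other factors.

(c) Compact induction from a Levi subgroup of $SL_m(D)$ to the corresponding one of $GL_m(D)$ is exact and faithful, preserves cuspidality and commutes with parabolic induction.
\end{proof}

So it suffices to prove Theorem \ref{thm:class} for isotropic, absolutely almost simple groups. We may take them simply connected for ``if'' and adjoint for ``only if''. Let $o$ be the order of $q$ modulo $\ell$. We use the affine Dynkin diagram over the maximal unramified extension of $F$, with its Frobenius action \cite{Tit}.

\begin{lem}\label{lem:cases}
Let $G$ be simply connected, absolutely almost simple and isotropic. Suppose that $G$ has an element of order $\ell$ and that $\ell\nmid n(G)$. Then one of the following holds.
\enuma{
\item $o=1$, $\ell\nmid|W_0|$, and every finite $\ell$-subgroup of $G$ lies in a split torus.
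\item $G=SL_m(D)$ with $D$ of degree $d$, $o\mid d$ and $\ell>m\ge2$.
\item $o=4$, the diagram is $\widetilde D_4$ or $\widetilde D_5$, and Frobenius permutes the four outer nodes cyclically.}
\end{lem}
\begin{proof}
Every finite $\ell$-subgroup lies in a parahoric subgroup. Since $\ell\nmid n(G)$, it is conjugate into $I$. So $\ell$ divides the order of the reductive quotient of $I$, which is
\begin{equation}\label{eq:torus}
(q-1)^{-1}\prod\nolimits_O(q^{|O|}-1),
\end{equation}
where $O$ runs through the Frobenius orbits on the diagram. Hence $o$ divides some $|O|$.

If the diagram has type $\widetilde A$ and Frobenius is a rotation, then $G=SL_m(D)$ and $o\mid d$. As $n(G)=\prod_{i\le m}(q^{di}-1)/(q^d-1)\equiv m!$ modulo $\ell$, we are in case (b).

Otherwise Frobenius is an automorphism of a tree or a reflection of a cycle, of order $t\le4$. It fixes a node or flips a simple edge. That gives a parahoric subgroup with $[K:I]=q+1$ or $q^3+1$. So $\ell\nmid q+1$, which means that $\ell$ is odd and $o\neq2$. If $t=3$, the diagram is $\widetilde D_4$ or $\widetilde E_6$. There is then a parahoric subgroup of type ${}^3D_4$, with $[K:I]$ divisible by $q^2+q+1$. So in that case $\ell\neq3$ and $o\neq3$. Therefore $o\in\{1,4\}$ and $\ell\nmid t$.

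If $o=4$, then $t=4$ and the diagram is $\widetilde D_n$, with the outer nodes permuted cyclically. For $n\ge6$ there is an orbit of two non-adjacent nodes, which gives $[K:I]=q^2+1$. So $n\le5$.

If $o=1$, then \eqref{eq:torus} has the same $\ell$-part as $(q-1)^{\dim A_0}$. Hence $A_0$ contains a Sylow $\ell$-subgroup of $I$. For a special parahoric subgroup $K$ we have $[K:I]\equiv|W_0|$ modulo $\ell$, so $\ell\nmid|W_0|$.
\end{proof}

For quasi-split $G$ only $o=1$ can occur here, which explains the simpler form of the condition in the introduction. For split $G$, every $[K:I]$ divides $|(G/B)(\F_q)|$.

\subsection{Absence of cuspidal subquotients}\

\begin{prop}\label{prop:suff}
Suppose that $G$ has no element of order $\ell$, or that $\ell\nmid|W_0|$ and every finite $\ell$-subgroup of $G$ lies in a split torus. Then $\ell$ is separating.
\end{prop}
\begin{proof}
Fix a Levi subgroup $L$. Let $C$ be the finite group of central elements of $\ell$-power order in $L$, and put $\Gamma=L^1/C$. The augmentation ideal of $kC$ is nilpotent, so in (S) we may assume that $C$ acts trivially on $\tau$. It suffices to show that every finitely generated cuspidal $k\Gamma$-module $\sigma$ is projective. For then a nonzero cuspidal subquotient of $I_Q^L\tau$ would produce a nonzero cuspidal $L^1$-submodule, which is impossible.

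\emph{Step 1: a cuspidal $\Gamma$-module $X$ is projective over every finite $\ell$-subgroup $S/C$ of $\Gamma$.} We use induction on $|S|$, and may assume $S\neq C$. The maximal split tori of $Z_G(S)^\circ$ are conjugate in that group, and one of them contains $S$. So all do. One of them contains $A_L$ and hence lies in $L$. After conjugation in $L$ we have $S\subset A_0$.

Pick $s\in S\setminus C$. Let $W_s$ be the group generated by the reflections in the roots of $(L,A_0)$ that are trivial on $s$. It fixes $s$. If those roots spanned the same space as all roots of $L$, then $\sum_{w\in W_s}w\beta=0$, and so $\beta(s)^{|W_s|}=1$, for every root $\beta$ of $L$. Since $\ell\nmid|W_0|$, $s$ would be central in $L$. Thus there is a proper parabolic subgroup of $L$ containing $A_0$, on whose unipotent radical $U$ the element $s$ has no nontrivial fixed point.

Choose $S$-stable compact open subgroups $U_i\subset U$, for $i\in\Z$, with $\bigcup U_i=U$ and $\bigcap U_i=1$, such that $U_i$ is normal in $U_{i+1}$ with abelian quotient. This is possible because $U$ is nilpotent. As $X_U=0$,
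\[
X=\bigoplus\nolimits_i(e_{U_i}-e_{U_{i+1}})X .
\]
The $i$-th summand is a sum of eigenspaces for nontrivial characters of $U_{i+1}/U_i$. By coprime action, $s$ fixes none of these characters. So $X|_S$ is a direct sum of modules induced from proper subgroups $S'\supset C$, of direct summands of $X|_{S'}$. The induction hypothesis applies.

\emph{Step 2: $\sigma$ has finite projective dimension.} Let $K\subset\Gamma$ be a compact open subgroup. Then $\sigma|_K$ is a direct sum of modules for quotients of $K$ by open normal pro-$p$ subgroups. A Sylow $\ell$-subgroup of such a quotient lifts to $K$, so $\sigma|_K$ is projective by Step 1. Hence the tensor product of $\sigma$ with the chain complex of the reduced building of $L$ is a finite projective resolution of $\sigma$.

\emph{Step 3: $\sigma$ is projective.} By (R1) there is a resolution
\[
0\to P_n\to\dots\to P_0\to\sigma\to0
\]
by finitely generated projective modules. Take $n$ minimal and suppose that $n>0$. The functor $\Ext^n_\Gamma(\sigma,-)$ is right exact.

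Let $X$ be finitely generated and cuspidal, and let $K$ be open and pro-$p$. By (R3),
\[
\Hom_\Gamma(\ind_K^\Gamma k,X)=X^K\quad\text{and}\quad\Hom_\Gamma(X,\ind_K^\Gamma k)=(X^K)^* .
\]
This duality is compatible with the action of the Hecke algebra. So $\Hom_\Gamma(X,P_i)$ is naturally dual to $\Hom_\Gamma(P_i,X)$. Since $P_n\to P_{n-1}$ is injective, $\Hom_\Gamma(P_{n-1},X)\to\Hom_\Gamma(P_n,X)$ is surjective. That is, $\Ext^n_\Gamma(\sigma,X)=0$.

For a properly induced representation of $L/C$, Frobenius reciprocity gives
\[
\Ext^n_\Gamma(\sigma,I_Q^L\tau)=\Ext^n\big((\ind_{L^1}^L\sigma)_{U_Q},\tau\big)=0 .
\]
Apply \eqref{eq:Xind} to $\ind_{L^1}^LP_n$, which maps onto $P_n$ over $L^1$. We find that $P_n$ is an extension of a finitely generated cuspidal module by a quotient of a finite sum of properly induced representations. So $\Ext^n_\Gamma(\sigma,P_n)=0$. Then $P_n\to P_{n-1}$ splits, contradicting the minimality of $n$.
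\end{proof}

In case (b) of Lemma \ref{lem:cases} we use the classification of M\'inguez and S\'echerre \cite[\S6]{MiSe}. Let $\rho$ be an irreducible supercuspidal $k$-representation of $GL_r(D)$. Let $e$ be the ramification index of the field $F[\beta]$ underlying a maximal simple type in $\rho$, and put $q(\rho)=q^{rd/e}$. Let $n(\rho)$ be the least $n\ge2$ with $1+q(\rho)+\dots+q(\rho)^{n-1}=0$ in $k$. For $i\ge0$, a representation induced from $n(\rho)\ell^i$ suitable unramified twists of $\rho$ has a cuspidal subquotient. Every irreducible cuspidal, non-supercuspidal representation arises in this way.

\begin{prop}\label{prop:A}
In case (b) of Lemma \ref{lem:cases}, $\ell$ is separating for $SL_m(D)$ if $\gcd(o,m!)=1$. Otherwise $\ell$ is not separating for $PGL_m(D)$.
\end{prop}
\begin{proof}
The number $n(\rho)$ is $\ell$ or a divisor $>1$ of $o$. If $\gcd(o,m!)=1$, it always exceeds $m$. Then Lemmas \ref{lem:sep}.a and \ref{lem:red}.c apply.

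Otherwise let $b\le m$ be a prime dividing $o$, and put $f=o/b$, a proper divisor of $d$. Let $\varpi_D$ be a uniformizer of $D$ with $\varpi_D^d=\varpi$. Then $\beta=\varpi_D^{-f}$ is minimal over $F$, and $F[\beta]/F$ is totally ramified of degree $d/f$. The simple types of $D^\times$ attached to $\beta$ are trivial on $1+\mf p_D^{f+1}\supset1+\mf p_F$. We choose the level zero part so that the type is trivial on $\mf o_F^\times$.

This gives a representation $\rho$ of $D^\times$ with unramified central character and $q(\rho)=q^f$. Hence $n(\rho)=b$. We obtain a counterexample to (S) for $GL_b(D)\times(D^\times)^{m-b}$. After an unramified twist it is trivial on the centre of $GL_m(D)$.
\end{proof}

\subsection{Existence of cuspidal subquotients}\

\begin{prop}\label{prop:St}
If $\ell$ divides $[K:I]$ for a parahoric subgroup $K\supset I$ of $G$, then $\ell$ is not separating.
\end{prop}
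\begin{proof}
We may assume that $K$ belongs to a facet of the apartment of $A_0$. Let $K^+$ and $I^+$ be the pro-$p$ radicals. The Steinberg module of $K/K^+$ over $k$ lies in $\ind_I^Kk$ and has a one-dimensional space of $I^+$-invariants. It is reducible because $\ell\mid[K:I]$, by a theorem of Steinberg \cite{Ste}. So $\ind_I^Kk$ has a composition factor $X$ with $X^{I^+}=0$.

Let $U\ $ be the unipotent radical of a minimal parabolic subgroup containing $A_0$. We have $G=UN_G(A_0)K$, and for $n\in N_G(A_0)$ the group $n^{-1}Un\cap K$ maps onto a Sylow $p$-subgroup of $K/K^+$. By Mackey's formula, $(\ind_K^GX)_U=0$.

If $\ell$ were separating, then by Theorem \ref{thm:dec} and \eqref{eq:adj} the representations with $\pi_U=0$ would form a direct factor of $\Rep_k(G)$. As $\ind_K^GX$ is a subquotient of $\ind_I^Gk$, the latter would have a nonzero quotient $\pi$ in that factor. But $\pi^I\neq0$, and $\pi^I\to\pi_U$ is injective because the double cosets are invertible in the Iwahori--Hecke algebra \cite{Cas,Vig3}.
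\end{proof}

In the last case we use representations of positive depth.

\begin{prop}\label{prop:D}
In case (c) of Lemma \ref{lem:cases}, $\ell$ is not separating for the adjoint group.
\end{prop}
\begin{proof}
Let $G$ be the adjoint group. It has rank one, and $\ell$ is an odd divisor of $q^2+1$. Let $P=MU$ and $\bar P=M\bar U$ be opposite minimal parabolic subgroups. Let $K=K_0$ be the stabilizer of the vertex at which the four outer simple affine roots vanish. Write $U_K=U\cap K$ and $\bar U_K=\bar U\cap K$.

\emph{Step 1: some $K$-modules.} Let $K^+\supset K^{++}$ be the first two Moy--Prasad subgroups of positive depth at this vertex. Let $K'$ be generated by $K^+$, $U_K$ and $\bar U_K$. It is normal in $K=K'M^1$, and $K'/K^+$ is a quotient of $SL_2(\F_{q^4})$ by a central subgroup. Let $Y_0,\dots,Y_3$ be the Frobenius twists of the standard representation of $SL_2(\F_{q^4})$. Listing the affine roots with the smallest positive value at the vertex, we see that $K^+/K^{++}$ is the $\F_q$-form of
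\[
Y_0\otimes Y_1\otimes Y_2\otimes Y_3\quad(\widetilde D_4),\qquad (Y_0\otimes Y_2)\oplus(Y_1\otimes Y_3)\quad(\widetilde D_5).
\]
The $\F_{q^2}$-form of $Y_0\otimes Y_2$ is the space of Hermitian matrices $y=\left(\begin{smallmatrix}a&b\\\bar b&c\end{smallmatrix}\right)$ for $\F_{q^4}/\F_{q^2}$. By self-duality, $y\otimes y^{(q)}$, respectively $(y,y^{(q)})$, defines a character $\psi_y$ of $K^+/K^{++}$, equivariantly in $y$. Looking at weights, we see that $\psi_y$ is trivial on $U\cap K^+$ if and only if $c=0$, and trivial on $\bar U\cap K^+$ if and only if $a=0$.

The stabilizer of $y_0=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ is $SU_2\cong SL_2(\F_{q^2})$. Let $H$ be its image in $K'/K^+$ and let $K_1$ be its preimage in $K'$. Put $U_1=U\cap K_1$ and $\bar U_1=\bar U\cap K_1$. The character $\psi_{y_0}$ extends to $U_1K^+$, trivially on $U_1$, and $U_1K^+/K^+$ is a Sylow $p$-subgroup of $H$. So $\psi_{y_0}$ extends to a character $\psi$ of $K_1$. On $U_1$ and $\bar U_1$, $\psi$ gives characters of the root groups of $H$ that are invariant under the diagonal torus. Since $q^2\ge4$, these are trivial.

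For a representation $\rho$ of $H$ put $X(\rho)=\ind_{K_1}^K(\psi\otimes\rho)$. This is a direct sum of $M^1$-translates of $\ind_{K_1}^{K'}(\psi\otimes\rho)=\bigoplus_yX_y$. Here $y$ runs through the orbit of $y_0$, and $K^+$ acts on $X_y$ by $\psi_y$. Only the $y$ with $c=0$ contribute to the $U_K$-invariants. They are conjugate to $y_0$ under $U_K(M\cap K')$, by surjectivity of the trace and Hilbert's Theorem 90. Thus
\begin{equation}\label{eq:XU}
X(\rho)^{U_K}\text{ is a direct sum of }M^1\text{-translates of }e_{U_K}X_{y_0}\cong\rho^{U_1}.
\end{equation}
For $u\in U_K\setminus U_1$ the matrix $u\cdot y_0$ has $a\neq0$, so $e_{\bar U_K}$ kills $X_{u\cdot y_0}$. The same holds with $U$ and $\bar U$ exchanged, and $[U_K:U_1]=q^2$. Hence
\[
e_{U_K}e_{\bar U_K}e_{U_K}=q^{-4}\,e_{U_K}\,e_{U_1}e_{\bar U_1}e_{U_1}\quad\text{on }X_{y_0}.
\]
In the Hecke algebra of $H$, $e_{U_1}e_{\bar U_1}e_{U_1}$ is $q^{-4}$ times the square of the standard generator. So $e_{U_K}e_{\bar U_K}e_{U_K}$ acts on $X(\rho)^{U_K}$ by a scalar $\gamma_\rho$ when $\rho$ is trivial or Steinberg, with
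\begin{equation}\label{eq:gamma}
\gamma_1=q^{-4},\qquad\gamma_{\St}=q^{-8}.
\end{equation}

\emph{Step 2: equal multiplicities.} Assume that $\ell$ is separating. By Theorem \ref{thm:dec}, representations over $k$ or over $\ell$-adic integers are direct sums of a cuspidal and a non-cuspidal part. By \eqref{eq:XU} and $G=PK$, $\ind_K^GX(\rho)$ is cuspidal whenever $\rho$ is.

The principal $\ell$-block of $H$ has two simple modules, the trivial one and a cuspidal one \cite{Bon}. Their projective covers $\mc P_1$ and $\mc P_0$ contain the trivial module twice and once, respectively, as a composition factor. They lift to modules with characters $1+\St$ and $\St+(\text{cuspidal})$. Taking the non-cuspidal part of $\ind_K^GX(\rho)$ is an exact functor of $\rho$, which preserves projectives and kills cuspidal modules. So it sends $\mc P_0$ and the trivial module to the same projective module, and it sends $\mc P_1$ to a direct sum of two copies of that module.

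Let $\pi$ be a $\overline\Q_\ell$-representation of finite length with an admissible lattice and without cuspidal constituents. Write $\mu_\rho(\pi)=\dim\Hom_K(X(\rho),\pi)$. Counting homomorphisms into the reduction of the lattice gives $\mu_1(\pi)+\mu_\St(\pi)=2\mu_\St(\pi)$. That is,
\begin{equation}\label{eq:mult}
\mu_1(\pi)=\mu_\St(\pi).
\end{equation}

\emph{Step 3: a contradiction.} Choose an irreducible $\overline\Q_\ell$-representation $\sigma$ of $M/Z$ with $\mu:=\mu_1(I_P^G\sigma)>0$. Realize the inductions of the twists $\sigma\otimes\chi$ on $K$, with parameter $t=\chi(h_\alpha)$. For $\rho\in\{1,\St\}$, the spaces $\Hom_K(X(\rho),I_P^G\sigma)$ and $\Hom_K(X(\rho),I_{\bar P}^G\sigma)$ have dimension $\mu$, by \eqref{eq:mult}. Fix bases, and let $d_\rho(t)$ and $\bar d_\rho(t)$ be the determinants of $J_{\bar P|P}$ and $J_{P|\bar P}$ between these spaces. Then $d_\rho\bar d_\rho=j_\sigma^\mu$.

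By Lemmas \ref{lem:polar}.a and \ref{lem:unit}, every zero or pole $t_0\neq0,\infty$ of $d_\rho$ is an $\ell$-adic unit. The order of $d_\rho$ at $t_0$ is $\sum_ii\,\mu_\rho(\pi_i)$, where the $\pi_i$ are the layers of the Jantzen filtration at $t_0$. These have admissible lattices and no cuspidal constituents. So by \eqref{eq:mult}, $d_1/d_\St$ is a monomial in $t$, and $\bar d_1/\bar d_\St$ is its inverse.

After replacing $t$ by $t^{-1}$ if necessary, $J_{\bar P|P}$ is a power series in $t$ and $J_{P|\bar P}$ is a power series in $t^{-1}$. Since $\bar U\cap UK=\bar U_K$ and $U\cap\bar UK=U_K$, the constant terms are the integrals over $\bar U_K$ and $U_K$. On
\[
\Hom_K(X(\rho),I_P^G\sigma)=\Hom_{M^1}(X(\rho)^{U_K},\sigma)
\]
their composition acts through $e_{U_K}e_{\bar U_K}e_{U_K}$. Thus $d_\rho(0)\bar d_\rho(\infty)=\gamma_\rho^\mu\neq0$. It follows that the above monomial is constant and that $\gamma_1^\mu=\gamma_\St^\mu$. This contradicts \eqref{eq:gamma}.
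\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
By Lemma \ref{lem:red} we may consider one isotropic, absolutely almost simple factor. If it has no element of order $\ell$, then $\ell$ is quasi-banal, and separating by Proposition \ref{prop:suff}. If $\ell\mid n(G)$, then $\ell$ is not quasi-banal, and not separating by Proposition \ref{prop:St}. Otherwise Lemma \ref{lem:cases} applies.

In case (a), $\ell$ is quasi-banal, and separating by Proposition \ref{prop:suff}. In case (b) we have $|W_0|=m!$, and Proposition \ref{prop:A} gives the claim. In case (c) we have $\gcd(o,|W_0|)=2$, so $\ell$ is not quasi-banal, and it is not separating by Proposition \ref{prop:D}.
\end{proof}

\end{document}
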